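# GUE statistics for the Laplacian on a hyperbolic surface with a random flat bundle

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Laplacian of a closed hyperbolic surface twisted by a flat $SU(N)$ bundle drawn from the Atiyah–Bott–Goldman measure. We prove that, as $N\to\infty$, its local eigenvalue statistics, averaged over any fixed energy interval above $1/4$, converge in probability to those of the sine process. The proof is a cavity argument that identifies the law of finitely many eigenvalues given the others. As an application, the level spacings of a single typical bundle follow the Gaudin–Mehta law. This establishes the large-rank form of the Bohigas–Giannoni–Schmit conjecture on every closed oriented hyperbolic surface.

## 1. Introduction

Quantum chaos asks how the dynamics of a classical system shows up in the spectrum of its quantisation. Its central prediction, due to Bohigas, Giannoni and Schmit [6], is that the eigenvalues of a chaotic system are spaced like those of a large Gaussian matrix. The relevant ensemble is the GUE when time reversal is broken. Laplacians on hyperbolic surfaces are the standard test case, and time reversal can be broken by twisting with a flat unitary bundle.

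No method is known for an individual operator, so the conjecture is studied for random ones. Rudnick [25] considered Weil–Petersson surfaces, and Naud [23] random covers with unitary twists. They recovered the random matrix variance of smooth linear statistics. In their iterated limits the window contains a diverging number of eigenvalues, so spacings are not seen. For random flat bundles of large rank, Magee [22] determined the limiting traces on closed surfaces, and Zargar [28] studied the spectral gap on cusped ones. Microscopic universality is known for several finite matrix models, among them free sums [11], polynomials in Wigner matrices [17] and, in a recent preprint, random regular graphs [24]. To our knowledge it had not been proved for any of the ensembles of surfaces or bundles above.

In this paper we prove it for flat $SU(N)$ bundles over an arbitrary closed oriented hyperbolic surface, under the canonical measure on their moduli space. The disorder has no independent entries, and even the holonomies of the generators are tied together by the surface relation.

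The strategy resembles the cavity method of Barbier and Sáenz [5] for a spherical spin glass with rotationally invariant couplings. They observed that finitely many coordinates feel the rest of the system only through a quadratic energy. This energy concentrates as a soft consequence of a known first-order limit, and replacing it by a constant gives explicit finite marginals. No rate of concentration is needed. In our setting the spins are eigenfunctions, the cavity is a microscopic window of the spectrum, and the first-order limit is Magee's theorem. As in [5], a region of small probability where the model degenerates is cut away. No local law is used as an input.

Several ideas are borrowed from earlier work. The passage from eigenvector concentration to microscopic loop equations, and from these to universality, appears in work of Bourgade and Huang [7] and of Guionnet, Huang and Wang [17]. Our concentration statement is a quantum ergodicity theorem of the type proved in [2, 21]. Energy averages of Herglotz functions were studied by Aizenman and Warzel [1], and the inequality that controls distant eigenvalues is a form of Clark's theorem [12]. The marginals we obtain are the DLR equations of the sine process [9, 14]; see [3, 10] for recent developments. We conclude from them with a theorem of Kuijlaars and Miña-Díaz [20].

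## 2. Description of the model and notation

Let $S=\Gamma\backslash\mathbb H$ be a closed, connected, oriented hyperbolic surface of genus $g\ge2$. Its area is $|S|=4\pi(g-1)$, and $D$ is a bounded fundamental domain. For $\rho\in\operatorname{Hom}(\Gamma,SU(N))$, let $\Delta_\rho\geq 0$ be the Laplacian on functions $\psi:\mathbb H\to\mathbb C^N$ with $\psi(\gamma x)=\rho(\gamma)\psi(x)$, normed in $L^2(D)$. Its eigenvalues are $\lambda_1\le\lambda_2\le\cdots$, with orthonormal eigenfunctions $\psi_a$. We write $\operatorname{tr}=N^{-1}\operatorname{Tr}$.

Matrix-valued functions and forms are always equivariant under $\operatorname{Ad}\rho$. Their inner product is $\int_D\operatorname{Tr}\alpha^*\alpha'$, with the unnormalised trace. Let $\operatorname{gap}(\rho)$ be the lowest eigenvalue of the Laplacian on traceless matrix-valued functions. It is positive exactly when $\rho$ is irreducible.

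The conjugacy classes of irreducible representations form a manifold $\mathcal M_N$. Its tangent space at $\rho$ is the space of harmonic $\mathfrak{su}(N)$-valued 1-forms. The $L^2$ metric is compatible with the Atiyah–Bott–Goldman symplectic form [4, 15], so the two define the same volume. We write $\mathbb P$ for this volume normalised to one.

The limiting density of states is
$$\sigma(\lambda)=(g-1)\tanh\big(\pi\sqrt{\lambda-1/4}\big)\,\mathbf 1_{\lambda>1/4}.$$
Fix a compact interval $I\subset(1/4,\infty)$ of positive length. For $E\in I$ set
$$\xi_{N,E}=\sum_a\delta_{x_a},\qquad x_a=N(\lambda_a-E).$$
When $E$ is random, it is uniform on $I$ and independent of $\rho$. Point configurations carry the vague topology. We denote by $\mathrm{Sine}_\sigma$ the determinantal process with kernel $\sin(\pi\sigma(x-y))/(\pi(x-y))$. Finally, $h^{[1]}(x,y)=(h(x)-h(y))/(x-y)$, with $h^{[1]}(x,x)=h'(x)$.

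## 3. Main results and application to level spacings

The first result describes a finite window of the spectrum given everything outside it.

**Theorem 3.1 (Marginals of a spectral window).** *The pairs $(E,\xi_{N,E})$ are tight. Let $(E,\xi)$ be a limit point. For almost every $E$, the following holds conditionally on $E$.*

*(i) Almost surely $\xi$ is simple, $\xi([0,K])/K$ and $\xi([-K,0])/K$ tend to $\sigma(E)$, and $\sum_{p\in\xi,\,0<|p|<K}1/p$ converges as $K\to\infty$.*

*(ii) Let $R>0$. Given the number $n$ of points in $(-R,R)$ and the configuration outside, the points inside have density proportional to*
$$\prod_{a<b\le n}(x_a-x_b)^2\prod_{a\le n}w_R(x_a),\qquad w_R(x)=\lim_{K\to\infty}\prod_{p\in\xi,\ R\le|p|<K}\Big(1-\frac xp\Big)^2.\tag{3.1}$$

The second result identifies the limit and shows that no average over bundles is needed.

**Theorem 3.2 (GUE statistics).** *The pair $(E,\xi_{N,E})$ converges in law to $(E,\xi)$, where $\xi$ has law $\mathrm{Sine}_{\sigma(E)}$ given $E$. Moreover, let $H$ be a bounded measurable function of configurations that is almost surely continuous under each $\mathrm{Sine}_\sigma$. Then, in probability,*
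$$\int_I H(\xi_{N,E})\,dE\longrightarrow\int_I\mathrm{Sine}_{\sigma(E)}(H)\,dE .\tag{3.2}$$

**Remark 3.3 (Scope).** No genericity is assumed, so $S$ may be arithmetic or have isometries. As in the original conjecture, the statistics are averaged along the spectrum, but the limit is taken in the rank. We make no claim about a single fixed energy, or about the high-energy limit at fixed rank.

**Application to level spacings.** Let $p_{\rm GUE}$ be the Gaudin–Mehta law, that is, the law of the gap after a typical point of $\mathrm{Sine}_1$.

**Corollary 3.4.** *Weakly, in probability,*
$$\frac1{\#\{a:\lambda_a\in I\}}\sum_{\lambda_a\in I}\delta_{N\sigma(\lambda_a)(\lambda_{a+1}-\lambda_a)}\longrightarrow p_{\rm GUE}.$$

*Proof.* Let $\varphi\in C_c((0,\infty))$. Take $H(\xi)=\varphi(\ell)/\ell$, where $\ell$ is the length of the gap of $\xi$ containing $0$. For every subinterval $J\subset I$, (3.2) gives
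$$\frac1N\sum_{\lambda_a\in J}\varphi\big(N(\lambda_{a+1}-\lambda_a)\big)\longrightarrow\int_J\sigma(E)\int\varphi\big(u/\sigma(E)\big)\,p_{\rm GUE}(du)\,dE .$$
So the joint empirical measure of positions and gaps converges vaguely on $I\times(0,\infty)$. By Lemmas 4.1 and 4.3 its total mass tends to $\int_I\sigma$, which is the mass of the limit. The convergence is therefore weak, and the claim follows. ∎

## 4. Technical results

Constants may depend on $S$ and on the energy range considered, but never on $N$ or $\rho$. We begin with the two properties of a typical representation that we need.

**Lemma 4.1 (Traces and gap).** *For each $\gamma\ne1$, $\operatorname{tr}\rho(\gamma)\to0$ in probability. There is $\kappa>0$ such that $\mathbb P(\operatorname{gap}(\rho)\ge2\kappa)\to1$.*

*Proof.* Magee [22] proved that $\mathbb E\operatorname{Tr}\rho(\gamma)=O_\gamma(1)$ for $\gamma\ne1$. Such a $\gamma$ has infinitely many conjugates. If $\gamma_1,\dots,\gamma_k$ are distinct conjugates, Cauchy–Schwarz gives
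$$|\operatorname{tr}\rho(\gamma)|^2=\Big|\operatorname{tr}\frac1k\sum_j\rho(\gamma_j)\Big|^2\le \frac1{k^2}\sum_{i,j}\operatorname{tr}\rho(\gamma_i^{-1}\gamma_j).$$
The mean of the right side tends to $1/k$, which proves the first claim.

Let $\mathsf h_t=\sum_\chi d_\chi e^{-tc_\chi}\chi$ be the heat kernel of $SU(N)$, and let $Z_N(s)=\sum_\chi d_\chi^{-s}$. By Sengupta's theorem [26], means of continuous invariant functions under $\mathbb P$ are the limits as $t\downarrow0$ of their normalised means under $\mathsf h_t(\prod_{i\le g}[A_i,B_i])\prod dA_i\,dB_i$.

Integrating out all handles but the first leaves the weight $\sum_\chi e^{-tc_\chi}d_\chi^{3-2g}\chi([A_1,B_1])$. Under Haar measure, $[A_1,B_1]$ has density $\sum_\chi\chi/d_\chi$, of squared $L^2$ norm $Z_N(2)$. By Cauchy–Schwarz the weight is within $(Z_N(2)(Z_N(2)-1))^{1/2}$ of $1$ in $L^1(dA_1dB_1)$. This tends to zero, since $Z_N(2)\to1$ [16].

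For independent Haar unitaries $A,B$, the norm of the average of $\operatorname{Ad}A^{\pm1},\operatorname{Ad}B^{\pm1}$ on traceless matrices tends in probability to $\sqrt3/2$ [18]. So, with $\mathbb P$-probability tending to one, all traceless matrices $Y_0$ satisfy
$$|Y_0|\le C|A_1Y_0A_1^*-Y_0|+C|B_1Y_0B_1^*-Y_0|.$$

We transfer this to $S$ as in Brooks [8]. Take a ball containing $D$ and its translates by the two generators. Let $Y$ be a traceless matrix-valued function, with mean $Y_0$ on the ball. By Poincaré's inequality, $Y-Y_0$ has $L^2$ norm at most $C\|dY\|$ there. Equivariance and the last display give $|Y_0|\le C\|dY\|$, and hence $\|Y\|\le C\|dY\|$. ∎

Call a sequence of representations, with $N\to\infty$ along any subsequence, *regular* if $\operatorname{gap}\ge\kappa$ and $\operatorname{tr}\rho(\gamma)\to0$ for all $\gamma\ne1$. By Lemma 4.1 there are events of probability tending to one from which every selection is regular. Thus a quantity that is uniformly bounded on $\{\operatorname{gap}\ge\kappa\}$, and tends to zero along regular sequences, tends to zero in mean on that event.

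The rest of this section is deterministic. **Bounds hold whenever $\operatorname{gap}(\rho)\ge\kappa$, and limits are taken along regular sequences.**

### 4.1 Uniform bounds for eigenfunctions and kernels

Let $\psi$ lie in the span of the $\psi_a$ with $\lambda_a\le\Lambda$, and let $\alpha$ be a harmonic 1-form. Interior elliptic estimates, applied to each coordinate and summed, give
$$\sup|\nabla^j\psi|\le C_{j,\Lambda}\|\psi\|,\qquad\sup|\alpha|\le C\|\alpha\|.\tag{4.1}$$
By duality, $\sum_{\lambda_a\le\Lambda}\nabla_j\psi_a(x)\nabla_j\psi_a(x)^*\le C\,\mathrm{Id}$ in any orthonormal frame. Write $\beta\cdot\nabla=\sum_j\beta_j\nabla_j$. Then every matrix-valued 1-form $\beta$ satisfies
$$\sum_{\lambda_a\le\Lambda}\|\beta\cdot\nabla\psi_a\|^2\le C\|\beta\|^2.\tag{4.2}$$
The same duality gives $\#\{\lambda_a\le\Lambda\}\le CN$.

Let $p_t$ and $q_t$ be the heat kernels of $\mathbb H$ on functions and on 1-forms, the latter for the Hodge Laplacian $\Delta_1$. The same kernels, acting on equivariant objects, give the twisted heat semigroups. Set $v_T=\int_1^{T+2}p_t\,dt$. The function $v_\infty$ is bounded and is dominated by the Green function, so $v_\infty(x,y)\le Ce^{-d(x,y)}$.

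**Lemma 4.2 (Heat kernel on 1-forms).** *For $T\ge2$ we have $|q_T|\le Cv_T$. As $T\to\infty$, $q_T(x,y)$ converges to $q_\infty(x,y)$, which is parallel transport multiplied by $(4\pi)^{-1}\cosh^{-2}(d(x,y)/2)$.*

*Proof.* Weitzenböck's formula and semigroup domination give $|q_t|\le e^tp_t$. The parabolic gradient and Harnack estimates give $|\nabla p_1|\le Cp_2$, and $p_2\le Cp_t$ for $t\in[3,4]$. The kernel $-\partial_tq_t$ is the sum of $d_xd_yp_t$ and its conjugate by the Hodge star. Writing $p_t=p_1*p_{t-2}*p_1$, we get $|\partial_tq_t|\le Cp_{t+2}$ for $t\ge2$. Integration from $2$ to $T$ proves the bound.

The limit is the kernel of the projection onto $L^2$ harmonic forms. In the disc model these are real and imaginary parts of $f\,dz$, with $f$ in the Bergman space. The formula is the identity $f(0)=\pi^{-1}\int f$ written in hyperbolic orthonormal frames. ∎

Put $T_N=\sqrt N$. For $\Gamma$-invariant functions $k,k'$ on $\mathbb H\times\mathbb H$, define
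$$\|k\|_N^2=\int_D\!\int_{\mathbb H}v_{T_N}\big(|k|^2+|d_xd_yk|^2\big),$$
$$\mathcal B_N(k,k')=4\int_D\!\int_{\mathbb H}k(y,x)\,\big\langle q_{T_N}(x,y),d_xd_yk'(x,y)\big\rangle\,dy\,dx .$$
The form $\mathcal B_N$ is bilinear, and $|\mathcal B_N(k,k')|\le C\|k\|_N\|k'\|_N$. Replacing $T_N$ by $\infty$ defines a Hilbert space $\mathcal K$, whose norm dominates every $\|\cdot\|_N$, and a form $\mathcal B$. By dominated convergence, $\mathcal B_N\to\mathcal B$ on $\mathcal K$, uniformly on compact sets.

For $\lambda\ge1/4$, let $u_\lambda(r)$ be the radial eigenfunction on $\mathbb H$ with $u_\lambda(0)=1$. Set $U_\lambda(x,y)=u_\lambda(d(x,y))/|S|$, and $U_\lambda=U_{1/4}$ for $\lambda<1/4$. The function $u_\lambda$ and its derivatives are $O((1+r)e^{-r/2})$, locally uniformly in $\lambda$. So $\lambda\mapsto U_\lambda$ is continuous into $\mathcal K$, and $c(\lambda,\lambda')=\mathcal B(U_\lambda,U_{\lambda'})$ is real and continuous.

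In frames parallel along the geodesic from $x$ to $y$, the tensor $d_xd_y\,u(d(x,y))$ is diagonal, with entries $-u''$ and $-u'/\sinh r$. Let $\tau(r)=\tanh(r/2)$. Then $\tau'=\tau/\sinh r$ and $\tau=\frac12\sinh r\cosh^{-2}(r/2)$. For $E\in I$, Lemma 4.2 gives
$$c(E):=c(E,E)=-\frac4{|S|}\int_0^\infty u_E\,(\tau u_E')'\,dr=\frac4{|S|}\int_0^\infty\tau\,(u_E')^2\,dr>0.\tag{4.3}$$

### 4.2 Concentration of the energies

Let $k_{ab}(x,y)=\psi_a(x)^*\psi_b(y)$. Let $B(x,y)$ be a smooth $\Gamma$-invariant kernel that vanishes for large $d(x,y)$. It acts on equivariant functions, with norm bounded independently of $\rho$. Its *energies* and their expected values are
$$B_{ab}=\langle\psi_a,B\psi_b\rangle=\int_D\!\int_{\mathbb H}B\,k_{ab},\qquad \omega_B(\lambda)=\int_D\!\int_{\mathbb H}B\,U_\lambda .$$

**Lemma 4.3 (Concentration of the energies).** *The measures $N^{-1}\sum_a\delta_{\lambda_a}$ converge vaguely to $\sigma(\lambda)d\lambda$. For every $\Lambda$,*
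$$\lim_{\delta\downarrow0}\limsup_{N\to\infty}\frac1N\sum_{\substack{\lambda_a,\lambda_b\le\Lambda\\|\lambda_a-\lambda_b|\le\delta}}\big|B_{ab}-\delta_{ab}\,\omega_B(\lambda_a)\big|^2=0.$$

*Proof.* Let $\mathcal N$ be the algebra of bounded operators on $L^2(\mathbb H)$ commuting with $\Gamma$. It has the trace $\operatorname{Tr}_\Gamma K=\int_DK(x,x)\,dx$. Let $K$ be one of $e^{-t\Delta}$, $e^{-t\Delta}B$ and $e^{-t\Delta}Be^{-t'\Delta}B^*$, with $t,t'>0$. Its twisted trace satisfies
$$\frac1N\operatorname{Tr}K_\rho=\sum_\gamma\operatorname{tr}\rho(\gamma)\int_DK(x,\gamma x)\,dx\longrightarrow\operatorname{Tr}_\Gamma K,$$
because the series converges absolutely. These traces are Laplace transforms, and the kernel of $f(\Delta)$ on $\mathbb H$ is $\int f(\lambda)U_\lambda\,\sigma(\lambda)d\lambda$. We obtain the vague limits
$$\frac1N\sum_a\delta_{\lambda_a}\to\sigma\,d\lambda,\qquad\frac1N\sum_aB_{aa}\delta_{\lambda_a}\to\omega_B\,\sigma\,d\lambda,\qquad\frac1N\sum_{a,b}|B_{ab}|^2\delta_{(\lambda_a,\lambda_b)}\to\mu.$$
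Here $\mu$ is the joint spectral measure of left and right multiplication by $\Delta$ on $L^2(\mathcal N,\operatorname{Tr}_\Gamma)$, at the vector $B$. After expanding the square, it suffices to show that the restriction of $\mu$ to the diagonal is $|\omega_B|^2\sigma\,d\lambda$.

That restriction is the spectral measure of the $L^2$ limit
$$\bar B=\lim_{T\to\infty}\frac1T\int_0^Te^{it\Delta}Be^{-it\Delta}\,dt.$$
The operator $\bar B$ is bounded and commutes with $\Delta$ and $\Gamma$. It therefore decomposes over the Plancherel decomposition $L^2(\mathbb H)=\int^\oplus\pi_\lambda$, and almost every fibre commutes with $\pi_\lambda(\Gamma)$.

By Cowling and Steger [13], an irreducible unitary representation of $PSL_2(\mathbb R)$ outside the discrete series stays irreducible on a lattice. So the fibres are scalars and $\bar B=\omega(\Delta)$ for some function $\omega$. Pairing with functions of $\Delta$ shows that $\omega=\omega_B$. ∎

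The gap upgrades this to convergence in $\|\cdot\|_N$.

**Proposition 4.4.** *Consider indices with $\lambda_a,\lambda_b\le\Lambda$. Then $\|k_{ab}\|_N\le C$. For every $\varepsilon>0$ there are numbers $e_{ab}\ge0$ such that, for large $N$,*
$$\|k_{ab}-\delta_{ab}U_{\lambda_a}\|_N^2\le\varepsilon+e_{ab},\qquad\text{and}\qquad\frac1N\sum_{|\lambda_a-\lambda_b|\le K/N}e_{ab}\to0\quad\text{for every }K.$$
*In particular, $N^{-1}\sum_{\lambda_a\le\Lambda}\|k_{aa}-U_{\lambda_a}\|_N^2\to0$.*

*Proof.* We have $|k_{ab}(x,y)|^2=\operatorname{Tr}P_a(x)P_b(y)$ with $P_a=\psi_a\psi_a^*$. The same identity holds for $|d_xd_yk_{ab}|^2$ with $P_a=\sum_j\nabla_j\psi_a\nabla_j\psi_a^*$. In both cases $P_a\geq0$ has bounded trace by (4.1). So $\|P_a\|\le C$, and the scalar part of $P_a$ has squared norm at most $C/N$. The gap controls the traceless part, and therefore
$$\int_D\!\int_{\mathbb H}p_t(x,y)\operatorname{Tr}P_a(x)P_b(y)=\langle P_a,e^{-t\Delta}P_b\rangle\le C\big(e^{-\kappa t}+N^{-1}\big).$$
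This bounds $\|k_{ab}\|_N$. It also shows that times $t\ge T_0$ contribute at most $C(e^{-\kappa T_0}+N^{-1/2})$ to its square.

For $t\le T_0$, large distances $d(x,y)$ contribute little, by (4.1). The corresponding tails of $U_\lambda$ are small by dominated convergence. Up to $\varepsilon/2$, it remains to control $k=k_{ab}-\delta_{ab}U_{\lambda_a}$ in $C^2$ on a compact subset of $\Gamma\backslash(\mathbb H\times\mathbb H)$.

These functions are bounded in $C^3$. By Arzelà–Ascoli there are finitely many kernels $B^j$, independent of $N$, such that the remaining contribution is at most $\varepsilon/2+\sum_j|\iint B^jk|^2$. Let $e_{ab}$ be this last sum and apply Lemma 4.3. ∎

### 4.3 Variation of the spectrum on the moduli space

Sums over $\alpha$ run over an orthonormal basis of $T_\rho\mathcal M_N$. Let $\beta_\alpha$ be the coexact traceless form with $d\beta_\alpha=-2\,\alpha\wedge\alpha$. Define
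$$V^\alpha=-2\,\alpha\cdot\nabla,\qquad c_{ab}=\sum_\alpha|V^\alpha_{ab}|^2,\qquad G_{ab}=\sum_\alpha V^\alpha_{aa}V^\alpha_{bb},$$
$$d_a=\frac2N\sum_\alpha\Big\langle\psi_a,\Big(\sum_j\alpha_j\alpha_j^*-\beta_\alpha\cdot\nabla\Big)\psi_a\Big\rangle,$$
where $V^\alpha_{ab}=\langle\psi_a,V^\alpha\psi_b\rangle$. Let $\mathcal L=\operatorname{div}\operatorname{grad}$ on $\mathcal M_N$.

**Lemma 4.5 (Derivatives of linear statistics).** *Let $\Phi$ be smooth and vanish for large arguments, and let $h=\Phi'$. Then $\operatorname{Tr}\Phi(\Delta_\rho)$ is smooth on $\mathcal M_N$, and*
$$\partial_\alpha\operatorname{Tr}\Phi(\Delta_\rho)=\sum_ah(\lambda_a)V^\alpha_{aa},\qquad\mathcal L\operatorname{Tr}\Phi(\Delta_\rho)=\sum_{a,b}h^{[1]}(\lambda_a,\lambda_b)\,c_{ab}+N\sum_ah(\lambda_a)\,d_a.$$

*Proof.* The Kuranishi chart sends a small harmonic form $\alpha$ to the flat connection $d+\alpha+b(\alpha)$. Here $b(\alpha)=\frac12\beta_\alpha+O(\|\alpha\|^3)$ is coexact.

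A unit coordinate direction $\alpha'$ is sent to the closed form $\alpha'+Db(\alpha)\alpha'$. Its squared norm is $1+O(\|\alpha\|^2)$, because the two summands are orthogonal. Its codifferential for the new connection is $O(\|\alpha\|)$, and hence so is its exact part. Its harmonic part thus has squared norm $1+O(\|\alpha\|^2)$. So the metric has vanishing first derivatives at the origin, and $\mathcal L=\sum_\alpha\partial_\alpha^2$ there.

Since $\alpha$ and $\beta_\alpha$ are coclosed, the Laplacian at the point $t\alpha$ of the chart is
$$\Delta_\rho+tV^\alpha+t^2\Big(\sum_j\alpha_j\alpha_j^*-\beta_\alpha\cdot\nabla\Big)+O(t^3).$$
Smoothness follows by a Riesz projection onto finitely many eigenvalues. The formulas are those of first and second order perturbation theory. ∎

The next lemma shows that eigenvalues interact only through the energies of their eigenfunctions.

**Lemma 4.6 (Interaction coefficients).** *For $\lambda_a,\lambda_b\le\Lambda$ the following hold.*

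*(i) $c_{ab}=\mathcal B_N(k_{aa},k_{bb})+O(1/N)$ and $G_{ab}=\mathcal B_N(k_{ba},k_{ab})+O(1/N)$.*

*(ii) The matrix $(G_{ab})_{\lambda_a,\lambda_b\le\Lambda}$ has norm at most $C$. Also $\sum_{b'}c_{ab'}\le CN$, where the sum is over all indices $b'$.*

*(iii) The quantity $N^{-1}\sum_{\lambda_a\le\Lambda}|d_a-1/\pi|^2$ is bounded and tends to zero.*

*Proof.* (i) Let $\Pi$ be the projection onto traceless harmonic forms, and let $J_{ab}=(d\psi_b)\psi_a^*$. Then $V^\alpha_{ab}=2\langle\alpha,J_{ab}\rangle$. Hence
$$c_{ab}=4\langle J_{ab},\Pi J_{ab}\rangle,\qquad G_{ab}=4\langle J_{aa},\Pi J_{bb}\rangle.$$
By the Hodge decomposition, $\|\Pi-e^{-T\Delta_1}\|\le e^{-\kappa T}$ on traceless forms. Also $\|J_{ab}\|\le C$, and the scalar part of $J_{ab}$ has squared norm $O(1/N)$. Replacing $\Pi$ by $e^{-T_N\Delta_1}$ therefore costs $O(1/N)$. Writing out the kernel gives (i).

For (ii) and (iii), we first show that $N^{-1}\sum_\alpha\alpha_j(x)\alpha_k(x)^*$ is bounded in operator norm, and that, uniformly in $x$ and in that norm,
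$$\frac1N\sum_\alpha\alpha_j(x)\alpha_k(x)^*\longrightarrow\frac{\delta_{jk}}{4\pi}\,\mathrm{Id}.\tag{4.4}$$
For a linear map $Q$ on $N\times N$ matrices, put $\mathsf C(Q)=N^{-1}\sum_YQ(Y)Y^*$, summed over any Hilbert–Schmidt orthonormal basis. For unit vectors $u,v$ we have $u^*\mathsf C(Q)v=N^{-1}\sum_lu^*Q(ve_l^*)e_l$. So $\|\mathsf C(Q)\|\le\|Q\|$.

The left side of (4.4) is $\mathsf C(\Pi(x,x)_{jk})$, which is bounded by (4.1). Evaluation at $x$ composed with $e^{-\Delta_1}$ is a bounded operator. Hence $\Pi(x,x)$ is within $Ce^{-\kappa T}$ of the restriction to traceless matrices of
$$\sum_\gamma q_T(x,\gamma x)\gamma_*\otimes\operatorname{Ad}\rho(\gamma).$$
Now $\mathsf C(\operatorname{Ad}U)=U\operatorname{tr}U^*$, and the projection onto scalar matrices is sent to $N^{-2}\mathrm{Id}$. For fixed $T$, only $\gamma=1$ survives as $N\to\infty$. Letting $T\to\infty$ and using Lemma 4.2 proves (4.4).

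(ii) By (4.2), the map $\alpha\mapsto(V^\alpha_{aa})_{\lambda_a\le\Lambda}$ is bounded into $\ell^2$, and $G$ is its Gram matrix. Moreover $\sum_{b'}c_{ab'}=\sum_\alpha\|V^\alpha\psi_a\|^2\le CN$, by (4.1) and the bound on the left side of (4.4).

(iii) By (4.4), the first term of $d_a$ tends to $1/\pi$ uniformly. Let $\bar\beta=N^{-1}\sum_\alpha\beta_\alpha$. The off-diagonal part of (4.4) shows that $d\bar\beta\to0$ uniformly in operator norm. Hence $\|\bar\beta\|^2\le\kappa^{-1}\|d\bar\beta\|^2=o(N)$, and (4.2) finishes the proof. The same steps give boundedness. ∎

### 4.4 Approximation of Cauchy sums

The estimates above have no rate, while the interaction between eigenvalues decays only like the inverse distance. Summing absolute values would lose a factor $\log N$. The next lemma avoids this loss.

From now on fix $\Lambda\ge\max I+1$. Fix also a smooth $\theta$ with values in $[0,1]$, equal to $1$ on $(-\infty,\Lambda]$ and to $0$ on $[\Lambda+1,\infty)$. Write $\theta_a=\theta(\lambda_a)$ and
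$$m_N(z)=\frac1N\sum_a\frac{\theta_a}{\lambda_a-z},\qquad m(z)=\int\frac{\theta(\lambda)\sigma(\lambda)}{\lambda-z}\,d\lambda.$$
On $I$, the boundary value $m(E)$ is continuous, with imaginary part $\pi\sigma(E)$.

Let $(t_a)$ be scalars, or kernels measured in $\|\cdot\|_N$. Let $t\in L^2(\theta\sigma\,d\lambda)$ take values in $\mathbb C$ or in $\mathcal K$, respectively. We say that $(t_a)$ has *profile* $t$ if for each $\varepsilon>0$ there is a Lipschitz function $t^\varepsilon$, within $\varepsilon$ of $t$ in $L^2(\theta\sigma\,d\lambda)$, such that
$$\limsup_N\frac1N\sum_a\theta_a\|t_a-t^\varepsilon(\lambda_a)\|^2\le\varepsilon^2.$$

**Lemma 4.7 (Control of distant eigenvalues).** *Fix $\zeta$ with $\operatorname{Im}\zeta>0$, and $L>0$. Put $z=E+\zeta/N$ and $C_t(z)=N^{-1}\sum_a\theta_at_a/(\lambda_a-z)$. Then*
$$\int_{\{|m_N(z)|\le L\}}\|C_t(z)\|^2\,dE\le\frac{4\pi L}N\sum_a\theta_a\|t_a\|^2,\qquad\operatorname{Leb}\{E:|m_N(z)|>L\}\le\frac CL.\tag{4.5}$$
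*If $(t_a)$ has a real profile $t$, there is a real $r_t\in L^2(I)$, depending only on $t$, such that*
$$\int_{I\cap\{|m_N(z)|\le L\}}\big\|C_t(z)-t(E)\,m_N(z)-r_t(E)\big\|^2\,dE\longrightarrow0.\tag{4.6}$$

*Proof.* For (4.5) it suffices to treat scalars. Let $A=\operatorname{diag}(\lambda_a)$ and $v_a=(\theta_a/N)^{1/2}$, on the indices with $\theta_a>0$. The matrix $R=(A-ivv^*/L-z)^{-1}$ satisfies
$$Rv=\frac{(A-z)^{-1}v}{1-im_N(z)/L},\qquad Rvv^*R^*\le L\operatorname{Im}R,\qquad\int_{\mathbb R}\operatorname{Im}R\,dE=\pi\,\mathrm{Id}.$$
Testing against the vector $(\bar t_av_a)$ gives
$$\int_{\mathbb R}\frac{|C_t(z)|^2}{|m_N(z)+iL|^2}\,dE\le\frac\pi{LN}\sum_a\theta_a|t_a|^2 .$$
This implies the first bound. The choice $t_a=1$ implies the second.

For (4.6), set
$$r_t(E)=\mathrm{p.v.}\!\int\frac{t(\lambda)\theta(\lambda)\sigma(\lambda)}{\lambda-E}\,d\lambda-t(E)\operatorname{Re}m(E).$$
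The map $t\mapsto r_t$ is bounded from $L^2(\theta\sigma\,d\lambda)$ to $L^2(I)$, because the Hilbert transform is bounded on $L^2$. By this and (4.5), we may assume that $t$ is Lipschitz and $t_a=t(\lambda_a)$. Then
$$C_t(z)-t(E)m_N(z)=\frac1N\sum_a\theta_a\frac{t(\lambda_a)-t(E)}{\lambda_a-z}.$$
The summands are uniformly bounded, and the limiting spectral measure has no atoms. So the sum converges boundedly to $r_t(E)$. ∎

## 5. Proofs of the main results

### 5.1 Proof of Theorem 3.1 by the cavity method

Let $s_N(\zeta)=m_N(E+\zeta/N)=\sum_a\theta_a/(x_a-\zeta)$, and set
$$\mathsf T_K=\sum_{\lambda_a\le\Lambda+1,\ |x_a|>K}\frac1{1+x_a^2}.$$
Integrating term by term gives $\int_I\mathsf T_K\,dE\le C/(1+K)$. Together with (4.5), this shows that the finite measures $\sum_a\theta_a(1+x_a^2)^{-1}\delta_{x_a}$ and the numbers $\operatorname{Re}s_N(i)$ are tight.

Pass to a subsequence along which they converge jointly with $E$. The limit consists of a point process $\xi=\sum_a\delta_{x_a}$, possibly with multiple points, and a function
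$$s(\zeta)=A+\sum_a\Big(\frac1{x_a-\zeta}-\frac{x_a}{1+x_a^2}\Big),\qquad A\in\mathbb R.\tag{5.1}$$
The law of $E$ is fixed, so test functions in this convergence may be multiplied by any integrable function of $E$.

Call $f$ *admissible* if
$$f=F\big(s(\omega),\xi(\eta_1),\dots,\xi(\eta_k)\big),$$
with $\operatorname{Im}\omega>0$, $\eta_j\in C_c^\infty(\mathbb R)$ and $F\in C_c^\infty(\mathbb C\times\mathbb R^k)$. We write $\partial_af$ for its derivative in $x_a$, computed with $\partial_as(\omega)=-(x_a-\omega)^{-2}$. Let $\mathbb E_E$ be the expectation given $E$.

**Proposition 5.1 (Cavity equation).** *For almost every $E$ there is a deterministic monic real quadratic polynomial $Q_E$ such that, for all admissible $f$ and all $\zeta$ with $\operatorname{Im}\zeta>0$,*
$$\mathbb E_E\big[f\,Q_E(s(\zeta))\big]=\mathbb E_E\sum_a\frac{\partial_af}{x_a-\zeta}.\tag{5.2}$$

*Proof.* At finite $N$, evaluate $f$ on $(s_N,\xi_{N,E})$. Let $\Omega$ be the set of $E\in I$ for which the argument of $F$ lies in its support. On $\Omega$ the value $s_N(\omega)$ is bounded. Consequently, on $\Omega$,
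$$\sum_{\lambda_a\le\Lambda+1}\frac1{1+x_a^2}\le C,\qquad|s_N(\zeta)|\le L,\qquad|\partial_af|\le\frac{C\,\mathbf 1_{\lambda_a\le\Lambda+1}}{1+x_a^2}.\tag{5.3}$$
The last bound includes the term containing $\theta'$, which is $O(N^{-2})$.

Put $z=E+\zeta/N$, $h(\lambda)=\theta(\lambda)/(\lambda-z)$ and $h_a=h(\lambda_a)$. Let $W=N^{-2}\operatorname{Tr}\Phi(\Delta_\rho)$ with $\Phi(\lambda)=-\int_\lambda^\infty h$.

Let $\chi$ be a smooth function of $\operatorname{gap}(\rho)$, equal to $0$ below $\kappa$ and to $1$ above $2\kappa$. It has compact support in $\mathcal M_N$. Adding a form $\alpha$ to the connection changes $\sqrt{\operatorname{gap}}$ by at most $2\sup|\alpha|$. So $\chi$ is Lipschitz uniformly in $N$, by (4.1). Integration by parts on $\mathcal M_N$ gives, for each $E$,
$$\mathbb E\big[\chi\,\big(f\,\mathcal LW+\operatorname{grad}f\cdot\operatorname{grad}W\big)\big]=-\mathbb E\big[f\operatorname{grad}\chi\cdot\operatorname{grad}W\big].\tag{5.4}$$
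On $\Omega$, Lemma 4.6(ii) and (5.3) give $|\operatorname{grad}W|^2\le CN^{-4}\sum_a|h_a|^2\le CN^{-2}$. So the right side is $O(1/N)$. We evaluate the left side in $L^1(\Omega,dE)$ along regular sequences.

*The gradient term.* By Lemma 4.5,
$$\operatorname{grad}f\cdot\operatorname{grad}W=\sum_{a,b}\frac{\theta_a\,G_{ab}\,\partial_bf}{x_a-\zeta}.$$
Since $\sum_aG_{ab}^2\le C$, Cauchy–Schwarz and (5.3) bound the terms with $\max(|x_a|,|x_b|)>K$ by $C(\mathsf T_K+\mathsf T_K^{1/2})$. The integral of this is $O(K^{-1/2})$.

On $\Omega$ the number of remaining pairs is bounded. Each pair occurs for a set of energies of measure at most $2K/N$. By Lemma 4.6(i) and Proposition 4.4, we may replace $G_{ab}$ by $\delta_{ab}c(E)$ in these terms. Letting $K\to\infty$ after $N\to\infty$, we obtain
$$\operatorname{grad}f\cdot\operatorname{grad}W=c(E)\sum_a\frac{\partial_af}{x_a-\zeta}+o(1).\tag{5.5}$$

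*The Laplacian term.* Let
$$j(\lambda,\lambda')=\frac{1-\theta(\lambda')}{\lambda-\lambda'}\,\mathbf 1_{\lambda\le\Lambda<\lambda'}.$$
A direct computation gives
$$h^{[1]}(\lambda,\lambda')=-h(\lambda)h(\lambda')+h(\lambda)j(\lambda,\lambda')+h(\lambda')j(\lambda',\lambda)+\ell_z(\lambda,\lambda'),$$
where $\ell_z$ is supported on $\lambda,\lambda'>\Lambda$. Both $j$ and $\ell_z$ are piecewise continuous and bounded by $C/\max(\lambda,\lambda')$. Both vanish unless $\min(\lambda,\lambda')\le\Lambda+1$. Also $\ell_z\to\ell_E$, which is real. By Lemma 4.5,
$$\mathcal LW=-\frac1{N^2}\sum_{a,b}h_ah_bc_{ab}+\frac1N\sum_ah_at_a+\frac1{N^2}\sum_{a,b}\ell_z(\lambda_a,\lambda_b)c_{ab},\tag{5.6}$$
with $t_a=d_a+2N^{-1}\sum_bj(\lambda_a,\lambda_b)c_{ab}$.

Consider the first sum. The function $N^{-1}\sum_a|h_a|$ has integral $O(\log N)$ over $I$, and it is $O(\sqrt N)$ on $\Omega$ by (5.3). So the errors $O(1/N)$ of Lemma 4.6(i) contribute $O(N^{-1/2}\log N)$ in $L^1(\Omega)$. What remains is $-\mathcal B_N(\mathbf k,\mathbf k)$, with $\mathbf k=N^{-1}\sum_ah_ak_{aa}$.

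By Proposition 4.4, the family $(k_{aa})$ has the real profile $U$. By (4.6),
$$\mathbf k=U_E\,s_N(\zeta)+r_U(E)+o(1)\qquad\text{in }L^2(\Omega;\|\cdot\|_N).$$
Up to $o(1)$, the first sum is therefore a quadratic polynomial in $s_N(\zeta)$ with leading coefficient $-c(E)$. Its coefficients are deterministic, real and integrable in $E$.

Consider the other two sums. By Lemma 4.6(ii), indices with eigenvalue above $\Lambda'$ contribute $O(1/\Lambda')$ to each $t_a$ and to the third sum. For fixed $\Lambda'$, Lemma 4.6(i) and Proposition 4.4 give
$$\frac1{N^2}\sum_{\lambda_a,\lambda_b\le\Lambda'}|c_{ab}-c(\lambda_a,\lambda_b)|^2\longrightarrow0.$$
With Lemmas 4.3 and 4.6(iii), it follows that $(t_a)$ has a deterministic real profile. It also follows that the third sum converges boundedly to a deterministic real function of $E$. Applying (4.6) to the second sum and using (4.3), we conclude that
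$$\mathcal LW=-c(E)\,Q_E(s_N(\zeta))+o(1)\qquad\text{in }L^1(\Omega).\tag{5.7}$$
Here $Q_E$ is monic, real and deterministic, and does not depend on $\zeta$ or $f$.

The same estimates, with (4.5) in place of (4.6), bound the errors in (5.5) and (5.7) uniformly on $\{\operatorname{gap}\ge\kappa\}$. So they vanish in mean. Integrate (5.4) against a bounded function of $E$, let $N\to\infty$, and divide by $c(E)>0$. This gives (5.2) for almost every $E$ and a countable dense set of pairs $(f,\zeta)$. Continuity extends it to all of them. ∎

We never have to compute $Q_E$, because the macroscopic density of states determines it.

**Lemma 5.2 (The cavity field).** *For almost every $E$, with $m=m(E)$, we have $Q_E(s)=(s-m)(s-\bar m)$ and*
$$\mathbb E_E|s(\zeta)-m|^2\le C_E\,(\operatorname{Im}\zeta)^{-2}.\tag{5.8}$$
*The limits in Theorem 3.1(i) hold almost surely, and $s(\zeta)=\operatorname{Re}m+\mathrm{p.v.}\sum_a(x_a-\zeta)^{-1}$.*

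*Proof.* Write $s=s(\zeta)$. In (5.2) take
$$f=\chi_0(s/L)\,\frac{\overline{Q_E(s)}}{1+|s|^2},$$
where $\chi_0\ge0$ is a smooth cutoff equal to $1$ near $0$. The gradient of this function of $s$ is at most $C_E/(1+|s|)$, uniformly in $L\geq1$. Also $\sum_a|x_a-\zeta|^{-3}\le\operatorname{Im}s/(\operatorname{Im}\zeta)^2$. Letting $L\to\infty$ gives
$$\mathbb E_E\frac{|Q_E(s)|^2}{1+|s|^2}\le\frac{C_E}{(\operatorname{Im}\zeta)^2}.\tag{5.9}$$

Let $\Psi(w)=w^l/(w+i)^2$ with $l\in\{0,1,2\}$. The functions $z\mapsto\Psi(m_N(z+\zeta/N))$ are uniformly bounded and holomorphic in the upper half-plane. Along regular sequences they converge there to $\Psi(m(z))$. Their boundary values therefore converge weak-$*$, so $\mathbb E_E\Psi(s(\zeta))=\Psi(m(E))$. By linearity,
$$\mathbb E_E\frac{Q_E(s(iK))}{(s(iK)+i)^2}=\frac{Q_E(m)}{(m+i)^2}.$$
By (5.9) the left side tends to zero as $K\to\infty$. Thus $m$ is a root of $Q_E$. Since $Q_E$ is real and $\operatorname{Im}m>0$, the other root is $\bar m$. For $\operatorname{Im}s\ge0$, the ratio $|s-\bar m|^2/(1+|s|^2)$ is bounded below. So (5.9) implies (5.8).

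By Borel–Cantelli, $s(ik)\to m$ almost surely along the integers. The Herglotz functions $\zeta\mapsto s(K\zeta)$ form a normal family, and every limit as $K\to\infty$ equals $m$ on the imaginary axis. So they converge to the constant $m$. Their representing measures $K^{-1}\sum_a\delta_{x_a/K}$ then converge vaguely to $\sigma(E)\,dx$. This gives the two counting limits.

Finally, let $b(u)=u/(1+u^2)-u^{-1}\mathbf 1_{|u|\ge1}$. By (5.1),
$$\operatorname{Re}s(iK)=A-\sum_{|x_a|<K}\frac{x_a}{1+x_a^2}+\frac1K\sum_ab(x_a/K)+o(1).$$
The function $b$ is odd and is $O(|u|^{-3})$ at infinity. The sums $K^{-1}\sum_a(1+x_a^2/K^2)^{-1}=\operatorname{Im}s(iK)$ stay bounded. So the term containing $b$ tends to zero. Hence the principal value of $\sum_ax_a/(1+x_a^2)$ exists and equals $A-\operatorname{Re}m$. The remaining claims follow. ∎

*Conclusion of the proof of Theorem 3.1.* By (5.8), we may remove the cutoff in $s(\omega)$ from (5.2). So (5.2) holds for $f=F(\xi(\eta_1),\dots,\xi(\eta_k))$ with $F\in C_c^\infty(\mathbb R^k)$. By conjugation it also holds for $\operatorname{Im}\zeta<0$.

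Let $\varphi\in C_c^\infty(\mathbb R)$, and let $\tilde\varphi$ be a compactly supported extension with $\bar\partial\tilde\varphi=O(|\operatorname{Im}\zeta|^3)$. Integrate (5.2) against $\pi^{-1}\bar\partial\tilde\varphi$; Fubini's theorem applies by (5.8). By the Helffer–Sjöstrand formula [19], this operation kills holomorphic functions and sends $(x-\zeta)^{-1}$ to $\varphi(x)$. It therefore sends $(x-\zeta)^{-1}(y-\zeta)^{-1}$ to $-\varphi^{[1]}(x,y)$. Lemma 5.2 then gives
$$\mathbb E_E\Big[f\;\mathrm{p.v.}\sum_{a,b}\varphi^{[1]}(x_a,x_b)+\sum_a\varphi(x_a)\,\partial_af\Big]=0.$$

Now let $\varphi$ be supported in $(-R,R)$. A statistic $\xi(\eta)$ with $\eta$ constant near the support of $\varphi$ contributes nothing to the last sum. Such statistics determine the outside configuration and the number $n$ of points inside. They can also be used to cut off large values of $n$. By a monotone class argument we may condition on these data. Almost surely, the conditional law $\nu$ of $x_1\le\dots\le x_n$ satisfies
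$$\int\Big[f\Big(\sum_{a,b\le n}\varphi^{[1]}(x_a,x_b)+\sum_{a\le n}\varphi(x_a)(\log w_R)'(x_a)\Big)+\sum_{a\le n}\varphi(x_a)\,\partial_af\Big]d\nu=0.\tag{5.10}$$
This holds for all $\varphi\in C_c^\infty((-R,R))$ and all polynomials $f$ in statistics $\xi(\eta)$ with $\eta\in C_c^\infty((-R,R))$.

We first exclude multiple points. For $f=\xi(\eta)$, (5.10) is linear in the function $\varphi(x)\eta(y)$. By density it extends to all test functions on $(-R,R)^2$. Apply it to
$$\varphi(x)\varphi(y)\,\varepsilon\, b_0\big((x-y)/\varepsilon\big),$$
where $b_0\in C_c^\infty(\mathbb R)$, $b_0(0)=0$ and $b_0'(0)=1$. These functions tend to zero uniformly as $\varepsilon\to0$, with bounded gradients. Let $n_p$ be the multiplicity of the site $p$. Dominated convergence gives
$$\int\sum_p(n_p^3-n_p)\,\varphi(p)^2\,d\nu=0.$$
So $\xi$ is simple, which completes (i).

Let $w$ denote the density (3.1). Take $\eta_1,\dots,\eta_n$ supported in disjoint intervals, listed in increasing order. Use (5.10) with $\varphi=\eta_l$ and $f=\prod_{k\ne l}\xi(\eta_k)$. The integrand vanishes unless each interval holds exactly one point. With $\Psi=\prod_k\eta_k(x_k)$, the identity becomes
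$$\int\partial_l(\Psi w)\,w^{-1}\,d\nu=0.$$
Such products span a dense set of test functions on the chamber $-R<x_1<\dots<x_n<R$. So $w^{-1}\nu$ has zero gradient there. The chamber is connected, so $\nu$ is proportional to $w$. This proves (ii). ∎

### 5.2 Proof of Theorem 3.2 by enlarging the cavity

We use the following theorem of Kuijlaars and Miña-Díaz [20, Theorem 1.3]. Let $(p_k)_{k\in\mathbb Z}$ be strictly increasing, with $p_{-1}<0\le p_0$. Suppose that $p_k/k\to1$ as $k\to\pm\infty$, and that $\sum1/p_k$ converges in principal value. Consider the orthogonal polynomial ensemble on $[-R,R]$ with $\#\{k:|p_k|\le R\}$ points and weight $\prod_{|p_k|>R}(1-x/p_k)^2$. Then its correlation kernel converges to $\sin\pi(x-y)/(\pi(x-y))$ as $R\to\infty$, uniformly on compact sets.

Let $(E,\xi)$ be a limit point, and condition on $E$. By Theorem 3.1(i), the configuration $\xi$ dilated by $\sigma(E)$ almost surely satisfies these hypotheses. Let $R\to\infty$ along values for which $\pm R$ are almost surely not points of $\xi$. By Theorem 3.1(ii), the conditional Laplace functionals of $\xi$ are Fredholm determinants of these kernels, rescaled by $\sigma(E)$. They therefore converge almost surely to the Laplace functionals of $\mathrm{Sine}_{\sigma(E)}$. Taking expectations shows that $\xi$ has law $\mathrm{Sine}_{\sigma(E)}$. The limit point is thus unique, which proves the first assertion.

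For (3.2), let $H_M(\xi)$ be the average of $H$ over the translates of $\xi$ by $-u$, for $u\in[0,M]$. Translating $\xi_{N,E}$ by $-u$ gives $\xi_{N,E+u/N}$. So replacing $H$ by $H_M$ changes the left side of (3.2) by $O(M/N)$. By the first assertion,
$$\limsup_{N\to\infty}\ \mathbb E\Big|\int_I\big(H(\xi_{N,E})-\mathrm{Sine}_{\sigma(E)}(H)\big)\,dE\Big|\le\int_I\mathrm{Sine}_{\sigma(E)}\big(|H_M-\mathrm{Sine}_{\sigma(E)}(H)|\big)\,dE .$$
The sine process is ergodic under translations [27], so the right side tends to zero as $M\to\infty$. ∎
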